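\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent\emph{Proof.}\hspace{3mm}}{\hspace*{\fill}$\square$\par\medskip}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\artanh}{\operatorname{artanh}}

\title{The solitary gravity wave of extreme form\\ is the highest solitary wave}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Plane potential solitary gravity waves over a horizontal bottom are studied. Their speed is known
to behave non-monotonically as the crest approaches stagnation. It is shown here that their height
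is strictly monotone all the way from the uniform flow to the wave of extreme form. Consequently,
the wave of extreme form is higher than every regular solitary wave, and each smaller height is
attained by exactly one wave. The proof starts from the Levi-Civita form of the Bernoulli equation.
This equation is continued from the free boundary into the fluid, which produces sign-definite
identities for the linearized problem and nearly sharp estimates of the velocity under the crest.
\end{abstract}

\section{Introduction}\label{sec1}

This paper deals with solitary gravity waves on a layer of an ideal incompressible fluid with a
horizontal bottom. The motion is plane and potential, and there is no surface tension. In the frame
moving with the wave, the flow is steady and tends at infinity to a uniform flow of depth $h$ and
speed $V$. We measure lengths and velocities in these units. The only parameter left is the squared
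Froude number
$$
\lambda=\mathrm{Fr}^2=\frac{V^2}{gh},
$$
where $g$ is the gravitational acceleration. The fluid fills the domain
$D=\{(x,y)\;|\;0<y<1+\eta(x)\}$ between the bottom $\varGamma_0$ and the unknown free boundary
$\varGamma$. The velocity $\boldsymbol u=(u_x,u_y)$ and the elevation $\eta\not\equiv0$ satisfy
\begin{align}
& D:\quad \partial_xu_x+\partial_yu_y=0,\quad \partial_xu_y-\partial_yu_x=0,\label{1.1}\\
& \varGamma_0\cup\varGamma:\quad \boldsymbol u\cdot\boldsymbol n=0,\label{1.2}\\
& \varGamma:\quad \lambda|\boldsymbol u|^2+2\eta=\lambda,\label{1.3}\\
& \eta\to0,\quad \boldsymbol u\to(1,0)\quad\text{uniformly as}\quad|x|\to\infty,\label{1.4}
\end{align}
where $\boldsymbol n$ is the normal to the boundary.

A solution is called a \emph{regular wave} if $\eta$ and $\boldsymbol u$ have finite norms in
$C^{2,\alpha}$ and $C^{1,\alpha}$, respectively, for some $\alpha>0$. It is called a \emph{wave of
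extreme form} if $\eta$ is continuous, even, and non-increasing for $x\ge0$, the same smoothness
holds locally away from the crest $(0,1+\eta(0))$, and $\boldsymbol u$ is continuous in
$\overline D$ and vanishes at the crest. Waves that differ by a horizontal shift are identified.
The number $a=\max\eta$ is the \emph{height} of the wave.

Since the time of Stokes, a wave with a stagnation point at the crest has been called the wave of
greatest height. Our aim is to justify this name for solitary waves. We prove that the height is a
global coordinate on the set of all solitary waves, and that it takes its largest value at the wave
of extreme form.

Let us recall what is known. The existence of small solitary waves is classical \cite{FH}, and they
are locally unique (see, e.g., \cite{W}). Amick and Toland \cite{AT} constructed a continuum of
regular waves along which the speed at the crest tends to zero, and obtained a wave of extreme form
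in the limit. Its crest is a corner of $120^\circ$ \cite{AFT,P1}. Every regular wave is
supercritical, symmetric, and monotone on either side of the crest \cite{CS,KLW}. The best upper
bound for the Froude number known to us is $\mathrm{Fr}<1.3451$ \cite{LW}, which gives $a<0.905$.
For periodic waves on deep water, Kobayashi \cite{K1,K2} gave computer-assisted proofs of uniqueness
for a range of crest speeds and for the wave of extreme form.

These results do not compare the heights of different waves, and the analogous statement about the
speed is false. Longuet-Higgins and Fenton \cite{LHF} found numerically that the speed, the mass,
and the energy reach their maxima before the extreme form is attained. Plotnikov \cite{P2} proved
that different solitary waves can have the same Froude number. The computed height, in contrast,
grows monotonically to the value $0.8332\ldots$ (see \cite{LHF,HVB}). As far as we know, neither
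this monotonicity nor the maximality of the wave of extreme form has been proved.

We start from the approach used by Mestnikova and Starovoitov \cite{MS} for the flow into a sink.
There, the Levi-Civita substitution turns the Bernoulli condition into a first order differential
equation for the speed. The whole problem then becomes one operator equation for the logarithmic
derivative of the speed, and uniqueness follows from an $L^2$-estimate of its linearization. That
estimate is a contraction and needs a large Froude number, whereas solitary waves have
$1<\lambda<2$. We replace it by exact weighted $L^2$-identities. The weights come from solving the
same differential equation in the complex domain. Analytic continuation by means of such an equation
goes back to Lewy \cite{L}, and was used for Stokes waves by Plotnikov \cite{P1} and by Plotnikov
and Toland \cite{PT}.

The plan is the following. In Section~\ref{sec2}, we pass to a half-strip and carry out the
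continuation. In Section~\ref{sec3}, we derive the weighted identities and, as a preparatory step,
arrange all waves into one curve (Theorem~\ref{t3.3}). The main results are in Section~\ref{sec4}:
the height has no critical points on this curve (Theorem~\ref{t4.5}), so it determines the wave and
is greatest for the wave of extreme form (Theorem~\ref{t4.6}). The only numerical input is a short
list of values of elementary functions, most of which are in the Appendix.

\section{Statement of the problem in a half-strip}\label{sec2}

\subsection{The Levi-Civita variables}\label{sec2.1}

\noindent\emph{Parameters of a wave.}\\
Let $s\in[0,1)$ be the value of $|\boldsymbol u|$ at the crest, and put
\begin{equation}\label{2.1}
\omega=\frac{1-s^2}2,\qquad b=\frac{1+s^2}2=1-\omega,\qquad \nu=\lambda s^3 .
\end{equation}
By \eqref{1.3}, $a=\lambda\omega$. We use the following published results.

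\begin{lemma}\label{t2.1}
1. {\rm(\cite{CS,KLW})} After a shift, the elevation of any regular wave is even and strictly
decreasing for $x>0$.\\
2. {\rm(\cite{AT})} Every value $\nu\in(0,1)$ is attained by a regular wave, and there exists a wave
of extreme form.
\end{lemma}
The parameter used in \cite{AT} is $6/(\pi\nu)$. From now on, a \emph{wave} is either a regular
wave with the crest at $x=0$ or a wave of extreme form.

\medskip\noindent\emph{The plane of the complex potential.}\\
Let $t=\varphi+i\psi$ be the complex potential and $W=dt/dz=u_x-iu_y$, where $z=x+iy$. We normalize
$t$ by $t=0$ at $z=0$. The stream function $\psi$ is bounded and harmonic, and equals $0$ on
$\varGamma_0$ and $1$ on $\varGamma$. Hence $t$ maps $D$ conformally onto the strip $0<\psi<1$. The
right half of $D$ goes to
$$
\varPi=\{t\;|\;\varphi>0,\ 0<\psi<1\},
$$
and the crest goes to $t=i$. We denote the upper, lower, and left sides of $\varPi$, without the
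point $i$, by $\varSigma$, $\varSigma_0$, and $\varSigma_c$, and regard $W$ as a function of $t$.

By the Hopf lemma and the maximum principle, $u_x>0$ in $\overline D$, except at the crest of a wave
of extreme form. Lewy's theorem \cite{L} shows that $W$ is holomorphic across $\varSigma$.
Further, $W$ is real on $\varSigma_0\cup\varSigma_c$, while $\Im W\ge0$ and $|W|\le1$ on
$\varSigma$. Therefore,
\begin{equation}\label{2.2}
0<\arg W<\pi/2,\quad |W|<1\quad\text{in }\varPi,\qquad
0<W<1\quad\text{on }\varSigma_0\cup\varSigma_c .
\end{equation}
We write
$$
W(\varphi+i)=\rho(\varphi)\,e^{i\theta(\varphi)},\qquad \tau=\log\rho,\qquad v(\psi)=W(i\psi).
$$
Thus, $v$ is the speed on the vertical line under the crest.

\medskip\noindent\emph{The Bernoulli equation.}\\
On $\varSigma$, we have $d\eta/d\varphi=\Im(1/W)=-\rho^{-1}\sin\theta$. Differentiating \eqref{1.3},
we get
\begin{equation}\label{2.3}
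\lambda\rho^2\rho'=\sin\theta,\qquad \rho(0)=s,\quad\rho(\infty)=1.
\end{equation}
If $\theta$ vanished at a point of $\varSigma$, then $\partial_\psi\arg W=\tau'$ would vanish there
too, contrary to the Hopf lemma. So $\theta>0$ and $\rho'>0$ for $\varphi>0$.

\medskip\noindent\emph{Two integral relations.}\\
Let $f$ be holomorphic in $\varPi$ and continuous in $\overline\varPi$, and let $f$ tend uniformly to
a real number $f_\infty$ as $\varphi\to\infty$. The Cauchy theorem gives
\begin{equation}\label{2.4}
\int_\varSigma\Im f\,d\varphi
=f_\infty-\int_{\varSigma_c}\Re f\,d\psi+\int_{\varSigma_0}\Im f\,d\varphi,
\end{equation}
provided that one of the two improper integrals converges. We have
\begin{equation}\label{2.5}
\int_0^1\frac{d\psi}v=1+a,\qquad \int_0^1v\,d\psi=1-ab=1-a+\frac{a^2}\lambda .
\end{equation}
Indeed, the first integral is the depth under the crest. The second relation is \eqref{2.4} with
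$f=W$, because $\int_\varSigma\rho\sin\theta\,d\varphi=\lambda(1-s^4)/4=ab$. These are the classical
balances of mass and momentum (cf.\ \cite{KP}). By the Cauchy--Schwarz inequality,
$(1+a)(1-ab)\ge1$, that is,
\begin{equation}\label{2.6}
\lambda\le1/b .
\end{equation}

\subsection{Continuation of the Bernoulli equation into the fluid}\label{sec2.2}

Let $t^*=\bar t+2i$ be the reflection of $t$ in the line $\psi=1$. Near $\varSigma$, the function
$R(t)=W(t)\overline{W(t^*)}$ is holomorphic, and $R=\rho^2$ on $\varSigma$. Equation \eqref{2.3}
says that
\begin{equation}\label{2.7}
\frac{dR}{dt}=\frac i\lambda\Big(\frac1W-\frac WR\Big)
\end{equation}
on $\varSigma$, and hence near $\varSigma$.

\begin{lemma}\label{t2.2}
For every wave, $R$ extends to a holomorphic solution of \eqref{2.7} on the set $\varphi>0$,
$0\le\psi\le1$. It satisfies $\Re R>0$ and $\Im R<0$ for $\psi<1$, and $R\to1$ uniformly as
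$\varphi\to\infty$.
\end{lemma}
\begin{proof}
Fix $\varphi>0$ and put $r=1-\psi$. Along this vertical segment,
\begin{equation}\label{2.8}
\lambda\,\partial_rR=\frac1W-\frac WR,\qquad
\frac\lambda2\,\partial_r\Im R^2=\Im\frac RW-\Im W .
\end{equation}
At $r=0$, we have $R>0$ and $\partial_r\Im R^2<0$, so $R$ enters the open fourth quadrant. As long as
it stays there, $\Im(R/W)<0$ by \eqref{2.2}, and $\Im R^2$ decreases. Hence $R$ can approach neither
the origin nor the sides of the quadrant. It cannot blow up either, since the first equation in
\eqref{2.8} gives
\begin{equation}\label{2.9}
|R|\le1+\frac1\lambda\int_0^1\Big(1+\frac1{|W|}\Big)d\psi .
\end{equation}
Thus, the solution continues analytically down to the bottom along every vertical segment. The last
assertion follows from the continuous dependence of solutions of \eqref{2.8} on the data, because
$R\equiv1$ is the solution for $W\equiv1$.
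\end{proof}

\begin{lemma}\label{t2.3}
Every wave has the following properties.\\
1. $-\pi/2\le\arg(R/W)<0$ in $\varPi$.\\
2. On $(0,1)$, $v'<0$ and the function $v^2/(1-v^2)$ is concave.\\
3. $|W(\varphi+i\psi)|\ge v(\psi)$ in $\varPi$, and $R$ is bounded.\\
4. $\lambda>1$.
\end{lemma}
\begin{proof}
The harmonic function $\arg(R/W)$ takes values in $(-\pi,0)$ and equals $-\theta>-\pi/2$ on
$\varSigma$. Its lower limits on $\varSigma_0\cup\varSigma_c$ are at least $-\pi/2$, since $\arg W$
vanishes there. The Phragm\'en--Lindel\"of principle gives the first assertion.

The formula $W(t)=\overline{(R/W)(t^*)}$ extends $W$ to the half-strip $\varphi>0$, $0<\psi<2$,
and $\Im W^2>0$ there. The function $\sigma=\cosh(\pi t/2)$ maps this half-strip onto the upper
half-plane, $\varPi$ onto the first quadrant, and $\varSigma_c\cup\varSigma_0$ onto $(0,\infty)$.
As functions of $\sigma$, both $W^2$ and $W^2/(1-W^2)$ map the upper half-plane into itself, are
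positive on $(0,\infty)$, and have finite limits at $0$. Each function $f$ with these properties has
the form
$$
f(\sigma)=c_0+c_1\sigma+\int_0^\infty\frac\sigma{\sigma+\xi}\,dm(\xi)
$$
with $c_0,c_1\ge0$ and a non-negative measure $m$ \cite[Theorem~6.2]{SSV}. So, being non-constant,
$f$ is concave with $f'>0$ on $(0,\infty)$. Moreover, $\Re f(\sigma)\ge f(\Re\sigma)$ for
$\Re\sigma>0$.

On $\varSigma_c$, the function $\sigma=\cos(\pi\psi/2)$ is concave and decreasing, which proves the
second assertion. In $\varPi$, we have $\Re\sigma\ge\cos(\pi\psi/2)$, whence
$|W|^2\ge\Re W^2\ge v^2$. Now \eqref{2.9} and \eqref{2.5} show that $R$ is bounded.

The last assertion is well known for regular waves \cite{AT,KLW}. Here is a proof for both kinds.
The inequality $\Re\big(W^2/(1-W^2)\big)\ge0$ on $\varSigma$ means that $\rho^2\le\cos2\theta$. In
particular, $\rho^3\le\cos\theta\le\theta^{-1}\sin\theta$. If $\lambda\le1$, then \eqref{2.3} gives
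$\tau'\ge\theta$. The positive function $I(\varphi)=\int_0^1\psi\arg W\,d\psi$ then satisfies
$I''=\theta-\tau'\le0$ on $(0,\infty)$ and tends to zero at infinity. This is impossible.
\end{proof}

Now let the wave be regular. By Lemma~\ref{t2.3} and \eqref{2.7}, $R^2$ has a bounded derivative in
$\varPi$. So $R$ extends continuously to $\overline\varPi$, with values in the closed fourth
quadrant. For $\beta\in[0,1)$, we introduce the weight
$$
M_\beta=\frac12\,R^\beta\Big(W+\frac RW\Big),\qquad
M_\beta\big|_\varSigma=\rho^{2\beta+1}\cos\theta .
$$
Let $\mu_\beta$ be the measure on $\varSigma_c\cup\varSigma_0$ that equals $\Re M_\beta\,d\psi$ on
$\varSigma_c$ and $-\Im M_\beta\,d\varphi$ on $\varSigma_0$.

\begin{lemma}\label{t2.4}
For a regular wave and $0\le\beta\le11/15$, $\mu_\beta$ is a probability measure. Moreover,
$d\mu_0\ge\frac12v\,d\psi$ on $\varSigma_c$.
\end{lemma}
\begin{proof}
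Formula \eqref{2.4} with $f=M_\beta$ shows that the total mass is $1$. On $\varSigma_0$, we have
$-\pi<\arg M_\beta\le0$. The bound for $\mu_0$ follows from $\Re R\ge0$. It remains to show that
$\Re M_\beta\ge0$ on $\varSigma_c$.

Write $R=X-iY$ on $\varSigma_c$, where $X,Y\ge0$, and put $Z=3v^2X-Y^2$. Where $R\ne0$, equation
\eqref{2.8} remains valid and gives
$$
\lambda v\,\partial_rX=1-\frac{v^2X}{|R|^2},\qquad \lambda v\,\partial_rY=\frac{v^2Y}{|R|^2}.
$$
Since $\partial_rv\ge0$, we find that
$$
\lambda v\,\partial_rZ\ge\frac{v^2}{|R|^2}\,(3X^2-Z).
$$
At a point where $Z<0$, we have $R\ne0$ and $\partial_rZ>0$. As $Z>0$ at $r=0$, it follows that
$Z\ge0$ on $\varSigma_c$.

We may assume that $Y>0$. Put $\xi=Y/(3v^2)$, so that $X\ge3v^2\xi^2$. Then
$$
|\arg R|\le\phi_1(\xi)=\arctan\frac1\xi,\qquad
|\arg(v^2+R)|\le\phi_2(\xi)=\arctan\frac{3\xi}{1+3\xi^2}.
$$
The derivative of $\frac45\phi_1+\phi_2$ has the sign of $(1-9\xi^2)(11+9\xi^2)$. Therefore,
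$$
\tfrac45\phi_1+\phi_2\le\tfrac45\arctan3+\arctan\tfrac34<1.643,\qquad
\phi_2\le\arctan\tfrac{\sqrt3}2<0.714 .
$$
Adding these inequalities with the weights $\frac{11}{12}$ and $\frac1{12}$, we obtain
$|\arg M_\beta|\le\frac{11}{15}\phi_1+\phi_2<1.566<\pi/2$.
\end{proof}

\section{The curve of solitary waves}\label{sec3}

\subsection{The operator equation}\label{sec3.1}

As in \cite{MS}, we take $\zeta=3\tau'$ as the unknown. Let $\mathcal B$ be the space of odd,
continuous, integrable functions on $\mathbb R$ that vanish at infinity, with the norm
$\|\zeta\|_{L^1}+\|\zeta\|_{L^\infty}$. For $\zeta\in\mathcal B$, put
$$
\tau(\varphi)=-\frac13\int_\varphi^\infty\zeta\,d\xi,\qquad \theta=\frac13H\zeta,\qquad
(H\zeta)(\varphi)=\frac1\pi\int_{\mathbb R}\log\coth\frac{\pi|\varphi-\xi|}4\;\zeta(\xi)\,d\xi .
$$
The operator $H$ has the symbol $k^{-1}\tanh k$, and its kernel is positive with integral $1$.
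Hence $\tau+i\theta$ is the trace on $\psi=1$ of a function $\varOmega$ that is holomorphic in the
strip $0<\psi<1$, continuous in its closure, real on $\varSigma_0\cup\varSigma_c$, and zero at
infinity. The map $\zeta\mapsto\varOmega$ is linear and bounded with respect to the uniform norm of
$\varOmega$. For a regular wave, $\zeta\in\mathcal B$, $W=e^\varOmega$, and \eqref{2.3} becomes
\begin{equation}\label{3.1}
\zeta=\varPhi(\zeta,\lambda),\qquad
\varPhi(\zeta,\lambda)=\frac3\lambda\,\exp\Big(\int_\varphi^\infty\zeta\,d\xi\Big)\,
\sin\Big(\frac13H\zeta\Big).
\end{equation}
The map $\varPhi:\mathcal B\times(0,\infty)\to\mathcal B$ is real-analytic.

Conversely, let $\zeta\ne0$ solve \eqref{3.1} and let $\sup|\theta|<\pi/2$. The operator $H$ maps
bounded functions to H\"older continuous ones and gains one derivative in H\"older spaces, so all
derivatives of $\zeta$ are bounded. Since $\Re e^{-\varOmega}>0$, the function
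$z=\int_0^te^{-\varOmega}dt$ is univalent in the strip and maps the line $\psi=1$ onto a graph.
Thus, $\zeta$ defines a regular wave. This wave is even, so its crest is at $x=0$ by
Lemma~\ref{t2.1}.

\subsection{Auxiliary results}\label{sec3.2}

We begin with a comparison of two arbitrary waves.

\begin{lemma}\label{t3.1}
For two waves, labelled by $j=1,2$, put $p_j=\lambda_j^{1/3}$ and $q_j=p_j\rho_j$. Then
\begin{multline}\label{3.2}
(p_1-p_2)^2\big((p_1+p_2)^2-4\big)+4\int_0^\infty(q_1-q_2)^2(q_1q_1'+q_2q_2')\,d\varphi\\
\le\big(\nu_1^{2/3}-\nu_2^{2/3}\big)^2 .
\end{multline}
\end{lemma}
\begin{proof}
Let $w_j=p_jW_j$ and $\widetilde w_j=p_jR_j/W_j$. With principal branches of the roots, define
$$
M=\frac12\Big(\sqrt{w_1}\sqrt{w_2}+\sqrt{\widetilde w_1}\sqrt{\widetilde w_2}\Big),\qquad
G=\frac{(\sqrt{w_1}-\sqrt{w_2})^2}{2\sqrt{w_1}\sqrt{w_2}} .
$$
By \eqref{2.2} and Lemma~\ref{t2.3}, $\Re M\ge0$ in $\varPi$, $\Im M\le0$ on $\varSigma_0$, and
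$G\ge0$ on $\varSigma_0\cup\varSigma_c$. The same lemma gives
$$
|MG|\le C\big(|W_1|+|W_2|\big)\Big(1+\frac1{|W_1W_2|}\Big)\le C\Big(2+\frac1{v_1}+\frac1{v_2}\Big).
$$
The right-hand side is integrable in $\psi$ by \eqref{2.5}.

We apply \eqref{2.4} to $f=MG$ in the half-strip $\varphi>\varepsilon$ and let $\varepsilon\to0$.
For each $\psi<1$, the function $M(\varepsilon+i\psi)$ stays bounded and $G(\varepsilon+i\psi)$ has a
non-negative limit. So the lower limit of $\Re(MG)$ is non-negative. Fatou's lemma and the
inequalities $p_j>1$ yield
$$
\int_\varSigma\Im(MG)\,d\varphi\le\frac12\big(\sqrt{p_1}-\sqrt{p_2}\big)^2\le\frac18(p_1-p_2)^2 .
$$
On $\varSigma$, we have $M=\sqrt{q_1q_2}\,\cos\frac{\theta_1+\theta_2}2$ and
$\Im G=\frac{q_1-q_2}{2\sqrt{q_1q_2}}\,\sin\frac{\theta_1-\theta_2}2$. Since
$\sin\theta_j=q_j^2q_j'$ by \eqref{2.3},
\begin{align*}
\Im(MG)&=\frac14(q_1-q_2)(\sin\theta_1-\sin\theta_2)\\
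&=\frac1{32}\big((q_1^2-q_2^2)^2\big)'+\frac18(q_1-q_2)^2(q_1q_1'+q_2q_2').
\end{align*}
It remains to integrate, using $q_j(0)=\nu_j^{1/3}$ and $q_j(\infty)=p_j$.
\end{proof}

Next, we consider the linearization of \eqref{3.1} at a regular wave. Let
$(\dot\zeta,\dot\lambda)\in\mathcal B\times\mathbb R$ be its solution; a dot marks the corresponding
variation of any quantity. Put
$$
c=\frac{\dot\lambda}{3\lambda},\qquad A+iB=\dot\varOmega+c,\qquad A_0=A|_{t=i},
$$
with real $A$ and $B$. Then $\dot v=v(A-c)$ and $\dot s=s(A_0-c)$. From \eqref{2.1} and
$a=\lambda\omega$, we get
\begin{equation}\label{3.3}
\dot\nu=3\nu A_0,\qquad \dot a=\lambda\big((1+\omega)c-s^2A_0\big).
\end{equation}
The variation of \eqref{2.3} is
\begin{equation}\label{3.4}
B\cos\theta=\lambda(\rho^3A)'\quad\text{on }\varSigma .
\end{equation}

\begin{lemma}\label{t3.2}
For $0\le\beta\le11/15$,
\begin{align}
\int A^2d\mu_\beta+2(1-\beta)\lambda\int_s^1\rho^{2\beta+3}A^2\,d\rho
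&=\lambda s^{2\beta+4}A_0^2-(\lambda-1)c^2,\label{3.5}\\
\int A\,d\mu_\beta-(2\beta+1)\lambda\int_s^1\rho^{2\beta+3}A\,d\rho
&=\lambda s^{2\beta+4}A_0-(\lambda-1)c.\label{3.6}
\end{align}
Here, $\rho$ serves as the coordinate on $\varSigma$.
\end{lemma}
\begin{proof}
Since $B=0$ on $\varSigma_0\cup\varSigma_c$, formula \eqref{2.4} with $f=M_\beta(A+iB)^n$ reads
$$
\int_\varSigma\rho^{2\beta+1}\cos\theta\,\Im(A+iB)^n\,d\varphi=c^n-\int A^nd\mu_\beta,\qquad n=1,2.
$$
By \eqref{3.4}, the left-hand side equals $\lambda\int\rho^{2\beta-2}\,d(\rho^6A^2)$ for $n=2$ and
$\lambda\int\rho^{2\beta+1}\,d(\rho^3A)$ for $n=1$. Integration by parts completes the proof.
\end{proof}

\subsection{Parametrization of the set of waves}\label{sec3.3}

\begin{theorem}\label{t3.3}
The parameter $\nu$ maps the set of all waves bijectively onto $[0,1)$. The pair $(\zeta,\lambda)$
is a real-analytic function of $\nu\in(0,1)$. The functions $s(\nu)$, $\lambda(\nu)$, and $a(\nu)$
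are continuous on $[0,1)$, and $s\to1$, $a\to0$ as $\nu\to1$.
\end{theorem}
\begin{proof}
Since $1<\lambda\le1/b$, every wave satisfies
\begin{equation}\label{3.7}
s^3\le\nu\le s^2<1,\qquad a\le1-s^2 .
\end{equation}
All values $\nu\in[0,1)$ occur by Lemma~\ref{t2.1}. If $\nu_1=\nu_2$, then \eqref{3.2} gives
$p_1=p_2$ and $q_1\equiv q_2$, so the two waves coincide. Inequality \eqref{3.2} also shows that
$\lambda(\nu)$ is continuous on $[0,1)$. The other assertions about $s$ and $a$ follow from
\eqref{2.1} and \eqref{3.7}.

At a regular wave,
$$
\partial_\zeta\varPhi\,\dot\zeta=\frac1\lambda H\dot\zeta
+\frac1\lambda\big(\rho^{-3}\cos\theta-1\big)H\dot\zeta+\zeta\int_\varphi^\infty\dot\zeta\,d\xi .
$$
The first operator on the right has norm at most $1/\lambda<1$. The other two are compact, because
they map the unit ball of $\mathcal B$ to a bounded equicontinuous family with uniformly small tails
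in $L^1$ and $L^\infty$. Hence the derivative of the map
$$
(\zeta,\lambda)\mapsto\Big(\zeta-\varPhi(\zeta,\lambda),\
\lambda\exp\Big(-\int_0^\infty\zeta\,d\xi\Big)\Big)
$$
is a Fredholm operator of index zero in $\mathcal B\times\mathbb R$. The second component of this
map is $\nu$. So, by \eqref{3.3}, an element of the kernel has $A_0=0$. Identity \eqref{3.5} with
$\beta=0$ then forces $c=0$ and $A=0$ on $\varSigma$, and the kernel is trivial. The inverse function
theorem provides an analytic curve of solutions of \eqref{3.1} through the given wave, parametrized
by $\nu$. These solutions are regular waves, as explained in Section~\ref{sec3.1}.
\end{proof}

\section{The height of the wave}\label{sec4}

\subsection{Estimates of the speed under the crest}\label{sec4.1}

Fix a regular wave. Let $P$ be the image of the measure $\frac{1-v}{av}\,d\psi$ under the map
$\psi\mapsto v(\psi)$. Relations \eqref{2.5} say that $P$ is a probability measure on $[s,v(0)]$
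with mean $b$. We need upper bounds for
$$
L=\int\frac{dP}{1-v}=1+\frac1a,\qquad N=\int\frac{1+v}{v^2}\,dP .
$$
Put $U=v^2/(1-v^2)$. The density of $P$ with respect to $dv$ is
$$
\frac{2\,\varpi(v)}{a\,|dU/d\psi|},\qquad\text{where}\quad\varpi(v)=\frac1{(1-v)(1+v)^2}.
$$
By the second assertion of Lemma~\ref{t2.3}, this density is the product of $\varpi$ and a
non-decreasing function on $(s,v(0))$. The next lemma is a case of the cut criterion of Karlin and
Novikoff \cite{KN}.

\begin{lemma}\label{t4.1}
Let $0<\alpha\le s<\gamma<1$, and let $p$ be a positive continuous function on $[\alpha,1)$ such that
$\varpi/p$ is non-decreasing on $[s,1)$. Let $P_*$ be the probability measure on $[\alpha,\gamma]$
with density proportional to $p$. If $P_*$ has mean $b$, then $\int G\,dP\le\int G\,dP_*$ for every
convex function $G$ on $(0,1)$.
\end{lemma}
\begin{proof}
The set where the density of $P$ exceeds that of $P_*$ is an interval. If this interval has zero
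length, then $P=P_*$. Otherwise, let $G_0$ be the affine function that agrees with $G$ at its ends.
Then $G\le G_0$ on the interval and $G\ge G_0$ outside it. Hence
$\int G\,d(P-P_*)=\int(G-G_0)\,d(P-P_*)\le0$.
\end{proof}

For real $k$, consider the convex function
$$
G_k(v)=\frac{(v^2-k)^2}{v^2(1-v)}=\frac{(1-k)^2}{1-v}+k^2\,\frac{1+v}{v^2}-1-v,
$$
and introduce the quantities
\begin{equation}\label{4.1}
E=\min_k\int G_k\,dP=\frac{LN}{L+N}-1-b,\qquad
\varTheta=1+\omega-\frac a{1+2ab}=1+\omega-\frac1{L+s^2}.
\end{equation}

\begin{lemma}\label{t4.2}
If $s\ge0.32$, then $\varTheta E<\omega^2$. If $s=0.32$, then $a>0.7$.
\end{lemma}
\begin{proof}
\emph{The case $s\ge1/3$.} The function $\varpi$ increases on $[1/3,1)$. So Lemma~\ref{t4.1} applies
with the uniform distribution on $[s,2b-s]$. We parametrize this interval by $v=s+(1-s)^2\xi$,
$\xi\in[0,1]$. First of all, we get $L\le(1-s)^{-2}\log(1/s)$. Since $(1-s)^{-1}\log(1/s)$
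decreases,
$$
(1-s)(L+s^2)\le\frac32\log3+\frac4{27}<\frac95,\qquad
\varTheta<1+\frac12(1-s)\Big(s-\frac19\Big)<1.1 .
$$
Next, the choice $k=b^2$ gives
$$
\frac E{\omega^2}\le\int_0^1\frac{(2\xi-1)^2}{1-(1-s)\xi}\cdot
\frac{(1-s)(1+b/v)^2}{(1+s)^2}\,d\xi .
$$
For fixed $\xi$, the first factor is non-increasing in $s$. So is the second one, since its
logarithmic derivative is
$$
-\frac1{1-s}-\frac2{1+s}+\frac{(2\xi-1)(1-s^2)}{v(v+b)},
$$
and $v\ge b\ge1/2$ for $\xi\ge1/2$. Hence the integral is largest at $s=1/3$, where it equals
$$
\frac{81}{16}\bigg(\Big(\frac{56}{81}\Big)^2\,\frac94\log3
+\Big(\frac{25}{81}\Big)^2\Big(\frac{27}7+\frac94\log\frac73\Big)-\frac{14}9\bigg)
=0.8858\ldots<0.9 .
$$
Thus, $\varTheta E<0.99\,\omega^2$.

\emph{The case $0.32\le s\le1/3$.} Here, $0.5512\le b\le5/9$ and $4/9\le\omega\le0.4488$. We apply
Lemma~\ref{t4.1} with $\alpha=0.32$ and $p=\varpi$. Let $b_*(\gamma)$, $L_*(\gamma)$, and
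$N_*(\gamma)$ be the averages of $v$, $1/(1-v)$, and $(1+v)/v^2$ with respect to $P_*$. The first
two increase with $\gamma$, and the third decreases. The table in the Appendix shows that
$b_*(\gamma)=b$ for some $\gamma\in(0.750,0.759)$. Therefore,
$$
L\le L_*(0.759)<2.463,\qquad N\le N_*(0.750)<5.881 .
$$
Now \eqref{4.1} gives $E<0.185$ and $\varTheta<1.061$, so
$\varTheta E<0.1963<16/81\le\omega^2$.

If $s=0.32$, then $b=0.5512$ and $\gamma<0.752$. Hence $1+1/a\le L_*(0.752)<17/7$, that is,
$a>0.7$.
\end{proof}

\subsection{Absence of critical points}\label{sec4.2}

We call a regular wave \emph{critical} if $da/d\nu=0$ at this wave. The derivative of
$(\zeta,\lambda)$ with respect to $\nu$ solves the linearized problem and has $A_0\ne0$. At a
critical wave, \eqref{3.3} shows that $c\ne0$ as well. After multiplication by a constant, we have
\begin{equation}\label{4.2}
\dot a=0,\qquad c=1,\qquad s^2A_0=1+\omega .
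\end{equation}

\begin{lemma}\label{t4.3}
There are no critical waves with $s\ge0.32$.
\end{lemma}
\begin{proof}
Assume \eqref{4.2}. The variation of \eqref{2.5} gives
\begin{equation}\label{4.3}
\int_0^1\frac{A-1}v\,d\psi=0,\qquad \int_0^1v\,(A-1)\,d\psi=-\frac{3a^2}\lambda=-3a\omega .
\end{equation}
Here and below, integrals in $\psi$ are taken over $\varSigma_c$. In particular,
$$
\ell:=\int_0^1vA\,d\psi=1-a(1+2\omega)=1+2ab-3a .
$$

Consider the measure $dm_1=d\mu_0-\frac12v\,d\psi$, which is non-negative by Lemma~\ref{t2.4}, and
the measure $dm_2=2\lambda\rho^3d\rho$ on $\varSigma$. Their masses are $(1+ab)/2$ and $2ab$. For
$\beta=0$, the right-hand sides of \eqref{3.5} and \eqref{3.6} are $1+a(2+\omega)$ and $\ell$. So
these identities become
\begin{gather*}
\frac12\int_0^1vA^2d\psi+\int A^2dm_1+\int A^2dm_2=1+a(2+\omega),\\
\int A\,dm_1-\frac12\int A\,dm_2=\frac\ell2 .
\end{gather*}
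The second one and the Cauchy--Schwarz inequality yield
$$
\int A^2dm_1+\int A^2dm_2\ge\frac{\ell^2}{2(1+2ab)} .
$$
Substituting this into the first one, we obtain
$$
\int_0^1v(A-1)^2d\psi\le2+2a(2+\omega)-\frac{\ell^2}{1+2ab}-2\ell+1-ab=9a\varTheta .
$$
On the other hand, \eqref{4.3} implies that, for every $k$,
$$
9a^2\omega^2=\Big(\int_0^1\Big(v-\frac kv\Big)(A-1)\,d\psi\Big)^2
\le9a\varTheta\int_0^1\frac{(v^2-k)^2}{v^3}\,d\psi=9a^2\varTheta\int G_k\,dP .
$$
Thus, $\omega^2\le\varTheta E$, which contradicts Lemma~\ref{t4.2}.
\end{proof}

For small $s$, we use a weight that is smaller near the crest.

\begin{lemma}\label{t4.4}
There are no critical waves with $s\le0.32$ and $a\ge0.7$.
\end{lemma}
\begin{proof}
Assume \eqref{4.2}, and put $\beta=11/15$ and $\delta=1-1/\lambda$. Since $\lambda=a/\omega$,
$$
\delta\ge\frac{2+5s^2}7 .
$$
We divide \eqref{3.5} and \eqref{3.6} by $\lambda$ and estimate the left-hand side of the second
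identity through the first one by the Cauchy--Schwarz inequality. This gives
\begin{equation}\label{4.4}
\big(\delta-s^{2\beta+2}(1+\omega)\big)^2\le(1-\delta+K)\big(s^{2\beta}(1+\omega)^2-\delta\big),
\end{equation}
where
$$
K=\frac{(2\beta+1)^2}{2(1-\beta)(2\beta+4)}=\frac{1369}{656}<2.087 .
$$
The last factor in \eqref{4.4} does not exceed
$$
J(s)=s^{2\beta}(1+\omega)^2-\frac{2+5s^2}7 .
$$
This function increases on $(0,0.32]$, because there
$$
J'(s)=s^{2\beta-1}(1+\omega)^2\Big(2\beta-\frac{2s^2}{1+\omega}\Big)-\frac{10}7s>2s-\frac{10}7s .
$$
We have $0.28^{22/15}<0.155$ and $0.32^{22/15}<0.1881$, whence $J(0.28)<0$ and $J(0.32)<0.036$.

For $s\le0.28$, the right-hand side of \eqref{4.4} is therefore negative, which is impossible. For
$0.28\le s\le0.32$, we have $1-\delta<0.659$, so the right-hand side is less than
$2.75\cdot0.036=0.099$. At the same time,
$$
\delta-s^{2\beta+2}(1+\omega)\ge\frac27+s^2\Big(\frac57-\frac32\cdot0.1881\Big)>0.319,
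$$
and the left-hand side exceeds $0.101$. This is again a contradiction.
\end{proof}

\subsection{The highest wave}\label{sec4.3}

\begin{theorem}\label{t4.5}
The inequality $da/d\nu<0$ holds for all $\nu\in(0,1)$.
\end{theorem}
\begin{proof}
Suppose that critical waves exist. The corresponding values of $\nu$ form a closed subset of
$(0,1)$. By Theorem~\ref{t3.3} and Lemma~\ref{t4.3}, this set is separated from $1$. Let $\nu_1$ be
its largest element. Then $s(\nu_1)<0.32$, so $s(\nu_0)=0.32$ for some $\nu_0\in(\nu_1,1)$.

On $(\nu_1,1)$, the positive function $a$ has no critical points and tends to zero as $\nu\to1$.
Hence it decreases there, and $a(\nu_1)>a(\nu_0)>0.7$ by Lemma~\ref{t4.2}. This contradicts
Lemma~\ref{t4.4}. Thus, $da/d\nu$ does not vanish on $(0,1)$, and its sign is determined by the
limit as $\nu\to1$.
\end{proof}

\begin{theorem}\label{t4.6}
Let $a_*$ be the height of the solitary wave of extreme form.\\
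1. Every regular solitary wave, whatever its Froude number, has height $a<a_*$.\\
2. For each $a\in(0,a_*)$, problem \eqref{1.1}--\eqref{1.4} has exactly one regular solution
$(\lambda,\eta,\boldsymbol u)$ of height $a$, up to a horizontal shift. The Froude number and the
function $\zeta\in\mathcal B$ depend real-analytically on $a$.
\end{theorem}
\begin{proof}
By Theorem~\ref{t3.3}, the regular waves correspond bijectively to $\nu\in(0,1)$, and the only wave
of extreme form corresponds to $\nu=0$. By Theorems~\ref{t3.3} and~\ref{t4.5}, the function $a(\nu)$
is continuous and strictly decreasing on $[0,1)$, from $a(0)=a_*$ to $0$. On $(0,1)$, it is
real-analytic with a non-zero derivative, so its inverse is real-analytic as well.
\end{proof}

\noindent\textbf{Remark.}
Lemma~\ref{t4.2} and the bound of \cite{LW} give $0.7<a_*<0.905$. Periodic waves are not covered by
our argument. For them, the vertical line under the trough contributes a term of the opposite sign
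to \eqref{3.5}, and we have not been able to control it.

\appendix
\section*{Appendix}

Here, we evaluate the averages used in the proof of Lemma~\ref{t4.2}. Let $[f]$ stand for
$f(\gamma)-f(0.32)$. Direct integration gives
$$
S:=2\int_{0.32}^\gamma\varpi\,dv=\Big[\artanh v-\frac1{1+v}\Big]
$$
and
$$
1+b_*=\frac2S\,\big[\artanh v\big],\qquad
L_*=\frac1S\Big[\artanh v+\frac v{1-v^2}\Big],\qquad
N_*=\frac2S\Big[\artanh v-\frac1v\Big].
$$
The values below are accurate to within one unit in the last digit.
$$
\begin{array}{c|c|c|c|c|c}
\gamma & [\artanh v] & S & b_* & L_* & N_*\\ \hline
0.750 & 0.641308 & 0.827455 & 0.55007 & 2.4159 & 5.8806\\
0.752 & 0.645895 & 0.832695 & 0.55134 & 2.4260 & 5.8632\\
0.759 & 0.662205 & 0.851276 & 0.55579 & 2.4623 & 5.8023
\end{array}
$$

\begin{thebibliography}{99}

\bibitem{AFT} C.J.~Amick, L.E.~Fraenkel, J.F.~Toland, On the Stokes conjecture for the wave of
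extreme form, \emph{Acta Math.} 148 (1982), 193--214.

\bibitem{AT} C.J.~Amick, J.F.~Toland, On solitary water-waves of finite amplitude, \emph{Arch.
Rational Mech. Anal.} 76 (1981), 9--95.

\bibitem{CS} W.~Craig, P.~Sternberg, Symmetry of solitary waves, \emph{Comm. Partial Differential
Equations} 13 (1988), 603--633.

\bibitem{FH} K.O.~Friedrichs, D.H.~Hyers, The existence of solitary waves, \emph{Comm. Pure Appl.
Math.} 7 (1954), 517--550.

\bibitem{HVB} J.K.~Hunter, J.-M.~Vanden-Broeck, Accurate computations for steep solitary waves,
\emph{J. Fluid Mech.} 136 (1983), 63--71.

\bibitem{KN} S.~Karlin, A.~Novikoff, Generalized convex inequalities, \emph{Pacific J. Math.} 13
(1963), 1251--1279.

\bibitem{KP} G.~Keady, W.G.~Pritchard, Bounds for surface solitary waves, \emph{Proc. Cambridge
Philos. Soc.} 76 (1974), 345--358.

\bibitem{K1} K.~Kobayashi, Numerical verification of the global uniqueness of a positive solution
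for Nekrasov's equation, \emph{Japan J. Indust. Appl. Math.} 21 (2004), 181--218.

\bibitem{K2} K.~Kobayashi, On the global uniqueness of Stokes' wave of extreme form, \emph{IMA J.
Appl. Math.} 75 (2010), 647--675.

\bibitem{KLW} V.~Kozlov, E.~Lokharu, M.H.~Wheeler, Nonexistence of subcritical solitary waves,
\emph{Arch. Rational Mech. Anal.} 241 (2021), 535--552.

\bibitem{L} H.~Lewy, A note on harmonic functions and a hydrodynamical application, \emph{Proc.
Amer. Math. Soc.} 3 (1952), 111--113.

\bibitem{LW} E.~Lokharu, J.~Weber, An improved upper bound for the Froude number of irrotational
solitary water waves, arXiv:2502.18181.

\bibitem{LHF} M.S.~Longuet-Higgins, J.D.~Fenton, On the mass, momentum, energy and circulation of a
solitary wave.~II, \emph{Proc. Roy. Soc. London A} 340 (1974), 471--493.

\bibitem{MS} A.A.~Mestnikova, V.N.~Starovoitov, Steady free surface potential flow of an ideal fluid
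due to a singular sink on the flat bottom, arXiv:1807.03679.

\bibitem{P1} P.I.~Plotnikov, Proof of the Stokes conjecture in the theory of surface waves,
\emph{Stud. Appl. Math.} 108 (2002), 217--244 (Russian original 1982).

\bibitem{P2} P.I.~Plotnikov, Nonuniqueness of solutions of the problem of solitary waves and
bifurcation of critical points of smooth functionals, \emph{Math. USSR-Izv.} 38 (1992), 333--357.

\bibitem{PT} P.I.~Plotnikov, J.F.~Toland, The Fourier coefficients of Stokes' waves, in:
\emph{Nonlinear Problems in Mathematical Physics and Related Topics~I}, Kluwer/Plenum, New York,
2002, 303--315.

\bibitem{SSV} R.L.~Schilling, R.~Song, Z.~Vondra\v{c}ek, \emph{Bernstein Functions: Theory and
Applications}, 2nd ed., De Gruyter, Berlin, 2012.

\bibitem{W} M.H.~Wheeler, Large-amplitude solitary water waves with vorticity, \emph{SIAM J. Math.
Anal.} 45 (2013), 2937--2994.

\end{thebibliography}

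\end{document}
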